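\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\mon}{\mathbf{m}}
\newcommand{\mush}{\mu\mathrm{sh}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
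\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\colim}{colim}

\title[Affine varieties and chromatic heights]{Affine varieties, microsheaves of spectra, \\ and chromatic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth complex affine varieties whose integral symplectic cohomology and wrapped Fukaya category vanish, but whose microlocal Fukaya category over the sphere spectrum does not. More precisely, every constructible set of Morava $K$-theories is the support of this category for some affine variety. As an application, we obtain diffeomorphic affine varieties, with isomorphic cylinders and vanishing symplectic cohomology, which are distinguished symplectically by exactly one prescribed Morava $K$-theory.
\end{abstract}

\maketitle
\tableofcontents

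\section{Introduction}
A smooth complex affine variety determines a Weinstein manifold, and hence has a symplectic cohomology and a wrapped Fukaya category. Given a stable framing, one can ask for versions of these invariants over the sphere spectrum $\bbS$. The closed-string version is the Floer homotopy type. The open-string version used in the present article is the category of microsheaves of spectra on the core, due to Nadler-Shende \cite{NS}; over $\bbZ$, it recovers the wrapped Fukaya category by Ganatra-Pardon-Shende \cite{GPS1}. (For obstructions to such lifts in the absence of a framing, cf.\ \cite{AGLW,War}.)

It is natural to ask how much these lifts know about \emph{algebraic} examples. Blakey \cite{Bla} studied the Floer homotopy type of the complement of a smooth ample divisor by means of relative Gromov-Witten moduli spaces. All the framed examples computed there split into Thom spectra, and the first question posed there is whether a splitting can hold over $\bbZ$ but fail over $\bbS$. Blakey-Porcelli found such a discrepancy over $MU$, cf.\ \cite[Section 1.3]{Bla}. We show that, for general affine varieties and on the open-string side, the discrepancy can be total: the integral theory can vanish while the spectral theory survives, at any prescribed prime and height.

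\subsection{Main results}
Let $\calP$ be the set consisting of a symbol $0$ and the pairs $(p,h)$, where $p$ is prime and $1\leq h\leq\infty$. To $\frakp\in\calP$ we attach the Morava $K$-theory $K_\frakp$, with $K_0=H\bbQ$ and $K_{(p,\infty)}=H\bbF_p$. Set $\hgt_p(\frakp)=h$ if $\frakp=(p,h)$, and $\hgt_p(\frakp)=0$ otherwise. A subset of $\calP$ is \emph{constructible} if it is a finite Boolean combination of sets $\{\hgt_p\geq a\}$ with $a<\infty$; equivalently, of supports of finite spectra.

Let $X$ be a simply connected, stably framed Weinstein manifold with core $\core$. Its \emph{chromatic support} is
\begin{equation}\label{eqn:support}
\Supp(X)=\big\{\frakp\in\calP:F\wedge K_\frakp\neq0\textrm{ for some }F\in\mush(\core;\bbS)\big\}.
\end{equation}
This set depends only on the symplectic manifold $X$. The vanishing or non-vanishing of ordinary symplectic cohomology records precisely which of the points $0$ and $(p,\infty)$ it contains, cf.\ Proposition \ref{prop:support}.

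\begin{thm}\label{thm:main}
For every constructible $C\subset\calP$, there is a simply connected, stably framed, smooth complex affine variety $X$ with $\Supp(X)=C$.
\end{thm}

Taking $C$ to be a point of finite height leads to the following.

\begin{thm}\label{thm:main2}
Let $p$ be a prime and $1\leq h<\infty$. There are simply connected, stably framed, smooth complex affine varieties $X$ and $X'$ such that:
\begin{enumerate}
\item $X\times\bbA^1\cong X'\times\bbA^1$ as varieties, and there is a diffeomorphism $X\to X'$ preserving the homotopy class of the almost complex structure;
\item the symplectic cohomology and the wrapped Fukaya category over $\bbZ$ vanish for both;
\item $\Supp(X)=\{(p,h)\}$ and $\Supp(X')=\emptyset$;
\item $X$ does not embed symplectically into $X'$, is not biholomorphic to $X'$, and is not symplectomorphic to a flexible Weinstein manifold.
\end{enumerate}
\end{thm}

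Theorem \ref{thm:main} also has a consequence which involves no spectra.

\begin{cor}\label{cor:primes}
For every integer $m\geq1$, there are smooth affine varieties $X_1,X_2$ such that, for every field $k$, we have $SH^*(X_1;k)\neq0$ if and only if $m=0$ in $k$, and $SH^*(X_2;k)\neq0$ if and only if $m\neq0$ in $k$.
\end{cor}

\begin{rem}
Weinstein manifolds whose Floer theory depends on the characteristic in a prescribed way were constructed by Abouzaid-Seidel \cite{AS} and Lazarev-Sylvan \cite{LS}; the analogy with localization in homotopy theory is developed in \cite{LST}. Murphy-Siegel \cite{MS} found non-flexible Weinstein manifolds with vanishing symplectic cohomology, detected by twisted coefficients. These constructions rely on the freedom to choose vanishing cycles or handles, which one does not have for a variety. Flexible affine varieties were found by Casals-Murphy \cite{CM}.
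\end{rem}

\subsection{A first look at the examples}
Our varieties are fiber bundles over affine homogeneous spaces. Their fibers are products of the hypersurfaces
\begin{equation}\label{eqn:intro}
\{\det A+z^2=1\}\quad\textrm{and}\quad\{w\det A+z^2=1\},\qquad A\in\Mat_n(\bbC),\;\;w,z\in\bbC.
\end{equation}
We will see that there is a polynomial generator $s_n\in MU_{2n-2}(\Omega SU(n))$ which the first hypersurface kills and the second inverts. Twisting by representations of $SU(n)$ converts these two operations into equations and inequations on a formal group law. These may involve the $p$-series, which vanishes for the additive law in characteristic $p$ but not for a law of finite height.

The analysis of \eqref{eqn:intro} has several antecedents. Nadler \cite{Nad} treated the abelian potential $z_1\cdots z_n$. Proposition \ref{prop:periodic} is an explicit instance of the spherical functor of a swappable stop, cf.\ Sylvan \cite{Syl} and Kuo-Li \cite{KL1}. Proposition \ref{prop:invert} is a spectral analogue, for the determinant, of Jeffs's Kn\"orrer periodicity theorem \cite{Jef}. The variety $X'$ is obtained by Danielewski's trick, cf.\ \cite{Fie}.

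\subsection{Questions and speculations}
Our theorems concern microsheaves. The Floer homotopy type $\mathfrak{F}$ considered in \cite{Bla} is expected to be the topological Hochschild homology of that category, up to a shift. We neither prove nor use this, so the following remains open.

\begin{conj}
For the varieties of Theorem \ref{thm:main}, $\mathfrak{F}\wedge K_\frakp\neq0$ if and only if $\frakp\in C$.
\end{conj}

We also expect $s_n$ to be the bordism class of the $\bbC P^{n-1}$-family of minimal holomorphic disks in $(\Mat_n(\bbC),U(n))$ through a boundary point. If so, our examples are governed by positive-dimensional moduli spaces of curves, as are the obstructions of \cite{Bla}.

\begin{ques}
Is the chromatic support of an affine variety always constructible?
\end{ques}

\begin{ques}
Can $X$ in Theorem \ref{thm:main2} be contractible? Can it be the complement of a smooth ample divisor?
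\end{ques}

\section{Recollections on microsheaves, after Nadler-Shende}
Unless stated otherwise, sheaves take values in $MU$-modules. Microsupports are taken in the cosphere bundle, and $\Sh_Z(M)$ denotes the category of sheaves on $M$ with microsupport in $Z\subset S^*M$.

\subsection{Microsheaves}
A contact manifold with a Maslov datum carries a sheaf of categories of microsheaves \cite[Theorem 1.1]{NS}. We write $\mush(Z)$ for the microsheaves defined near, and supported on, a locally closed set $Z$. A subset of an exact symplectic manifold is viewed in the zero level of the contactization.

A stable framing of the contact distribution gives a Maslov datum over $\bbS$. The Maslov obstruction is given by the $J$-homomorphism \cite{Jin}, so the Thom isomorphism gives a null-homotopy of $BSU\to B^2\Pic(MU)$ compatible with direct sums. Hence a contact manifold with trivialized canonical bundle has a preferred datum over $MU$. It is natural under open embeddings, and agrees with the datum given by any stable framing inducing the trivialization. We always use this datum. On a simply connected manifold, the trivialization is unique up to homotopy.

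We use the following standard properties, cf.\ \cite{KS,Gui,NS,GPS1}.
\begin{enumerate}
\item[(M1)] On a smooth Legendrian $L$, microsheaves form a local system of categories with fiber the category of $MU$-modules. If $L$ is simply connected and stably framed, then $\mush(L)\simeq\Loc(L)$, canonically up to a shift. We identify $\Loc(L)$ with modules over $MU[\Omega L]=MU\wedge\Omega L_+$.
\item[(M2)] If $Z$ is subanalytic and isotropic, then $\mush(Z)$ is presentable, restriction to open subsets preserves limits and colimits, and extension of coefficients is given by passing to module objects. A microsheaf which vanishes on the smooth Legendrian locus is zero.
\item[(M3)] There is an external product $\boxtimes$, compatible with restriction to open subsets and with (M1), and $\mush(Z\times\bbR^k)\simeq\mush(Z)$ after stabilizing by $T^*\bbR^k$, cf.\ \cite{KL2,LNS}.
\item[(M4)] (Microlocal cut-off.) Suppose a closed set $Z\subset S^*M$ meets $S^*_oM$ in a single point. The stalk of $\mush$ on $Z$ at this point is the category of germs at $o$ of sheaves with microsupport in $Z$, modulo constant sheaves.
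\end{enumerate}
A free orbit of a compact group is always framed by the generating vector fields. By restricting a microsheaf to such an orbit inside a Legendrian, we mean restricting it to a product neighborhood of the orbit.

\subsection{Chromatic support}
Let $X$ be a simply connected Liouville manifold of finite type with $c_1=0$, whose core $\core$ is Whitney stratified and isotropic. Define $\Supp(X)$ as in \eqref{eqn:support}, using $MU$-coefficients. For stably framed $X$ the two definitions agree, by (M2) and because $K_\frakp$ is a retract of $MU\wedge K_\frakp$.

\begin{prop}\label{prop:support}
Let $X,X'$ be as above and of the same dimension.
\begin{enumerate}
\item If a neighborhood of $\core$ embeds symplectically into $X'$, then $\Supp(X)\subset\Supp(X')$.
\item Suppose $X$ is Stein and stably framed. Let $k$ be a field, and let $\frakp$ be $0$ or $(p,\infty)$ according to its characteristic. Then
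\[
\frakp\notin\Supp(X)\iff\mathcal{W}(X;k)=0\iff SH^*(X;k)=0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The embedding in (1) is exact near $\core$, by simple connectivity. The quantization theorem of \cite{NS} associates to it a fully faithful functor $\mush(\core)\to\mush(\core')$; cf.\ also \cite{Li} for this formulation. The functor is composed of pullbacks, pushforwards, and microlocalization equivalences, so it takes $K_\frakp$-modules to $K_\frakp$-modules. If $F\wedge K_\frakp\neq0$, its image $F'$ is non-zero and is a retract of $F'\wedge K_\frakp$.

In (2), the first condition says $\mush(\core;k)=0$. By (1), we may test this on a generic real analytic Weinstein structure. For such a structure, $\mush(\core;k)$ is the category of modules over $\mathcal{W}(X;k)$ \cite[Theorem 1.4]{GPS1}. Finally, $SH^*(X;k)$ is the Hochschild cohomology of $\mathcal{W}(X;k)$, as a unital ring, for every Weinstein manifold \cite{Gan,CDGG,GPS2}.
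\end{proof}

\subsection{Isotopies and doubling}
Let $M$ be a closed manifold. By \cite{GKS}, an isotopy $L_a$ of closed Legendrians in $S^*M$ extends each $F_0\in\Sh_{L_0}(M)$ uniquely to a family $F_a$ microsupported on the Legendrian movie of the isotopy. This gives equivalences $\Sh_{L_0}(M)\simeq\Sh_{L_a}(M)$. They preserve the local systems of (M1) up to a shift, since these vary locally constantly in $a$.

If the isotopy is non-negative, there are continuation maps $F_a\to F_b$ for $a\leq b$. They induce equivalences on $\Hom(-,F')$ whenever the isotopy avoids the microsupport of $F'$, cf.\ \cite{Kuo}.

Now let $L\subset S^*M$ be a closed Legendrian, $T_\varphi$ a Reeb flow, and $L_\varphi=T_\varphi L$. Let $L^\prec\subset S^*(M\times(-\infty,\delta)_q)$ be the cusped Legendrian whose slice is $L_{-q^{3/2}}\cup L_{q^{3/2}}$ for $q\geq0$ and is empty for $q<0$. Write $r:\Sh_L(M)\to\mush(L)$ for microlocalization.

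\begin{thm}[Doubling, \cite{Gui,NS,KL1}]\label{thm:doubling}
Let $\delta>0$ be small. Microlocalization identifies $\mush(L)$ with the category of sheaves microsupported on $L^\prec$ which vanish for $q<0$. Let $D_\epsilon(\rho)$ be the slice at $q^{3/2}=\epsilon$ of the sheaf corresponding to $\rho$, normalized to have microlocalization $\rho$ along $L_{-\epsilon}$. Then it has microlocalization $\rho[-1]$ along $L_\epsilon$, and
\begin{equation}\label{eqn:adjunction}
\Hom(D_\epsilon(\rho),F)\simeq\Hom(\rho,rF),\qquad F\in\Sh_L(M).
\end{equation}
\end{thm}

The first assertion is the antimicrolocalization theorem of \cite{NS}, and \eqref{eqn:adjunction} is the description of the left adjoint of $r$ in \cite[Section 4]{KL1}. Both are invariant under contact isotopy, so they require no analyticity or genericity of $L$.

\section{Lagrangian cones}
Let $V=\bbC^N$, $N\geq3$, with coordinates $x+iy$ and Liouville form $\lambda_V=\frac12(x\,dy-y\,dx)$. For a closed Legendrian $L\subset S^{2N-1}$, set
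\begin{equation}
\Phi(L)=\mush(\bbR_{\geq0}\cdot L).
\end{equation}
Let $r:\Phi(L)\to\mush(L)$ be restriction to the punctured cone.

\subsection{Cones as fronts}
Let $\Sigma\cong S^N$ be the quotient of $(\bbR^N_x\times\bbR_u)-0$ by the dilations $(x,u)\mapsto(cx,c^2u)$. It is the union of $S^{N-1}\times\bbR$ and two poles; the \emph{north pole} is the positive $u$-axis. Setting $u=\frac12x\cdot y$ and normalizing $|x|=1$ identifies $S^{2N-1}-i\bbR^N$ with $J^1S^{N-1}\subset S^*\Sigma$.

\begin{lem}\label{lem:front}
If $L\cap i\bbR^N=\emptyset$, then $\Phi(L)$ is the category of sheaves in $\Sh_L(\Sigma)$ which vanish at the north pole, and $r$ is microlocalization.
\end{lem}

\begin{proof}
The substitution $u=\tau+\frac12x\cdot y$ identifies $(V\times\bbR,d\tau+\lambda_V)$ with $J^1\bbR^N\subset S^*\bbR^{N+1}$. On the cone, $|y|\leq C|x|$ for some $C$. Thus its front lies in $\{|u|\leq\frac12C|x|^2\}$, and its only point over the origin is $du$.

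By (M1), $\Phi(L)$ is the stalk at the vertex. By (M4), this is a category of germs $F$ modulo constant sheaves. Taking the cofiber of the map from the constant sheaf with value $F_0$ identifies it with the full subcategory of germs with $F_0=0$. The covectors of the cone annihilate $x\partial_x+2u\partial_u$. Hence such a germ is the extension by zero of the pullback of some $\overline{F}\in\Sh_L(\Sigma)$.

Conversely, such an extension is microsupported on the union of the cone and $S^*_0\bbR^{N+1}$. Since $S^*_0\bbR^{N+1}-\{du\}$ is a connected smooth Legendrian, it is disjoint from the microsupport exactly when the microstalk at $-du$ vanishes. Computed with the function $C|x|^2-u$, this microstalk is the fiber of the map from $F_0=0$ to the stalk of $\overline{F}$ at the north pole.
\end{proof}

\begin{lem}\label{lem:isotopy}
A Legendrian isotopy $L_a\subset S^{2N-1}$ induces an equivalence $\Phi(L_0)\simeq\Phi(L_1)$ compatible with $r$.
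\end{lem}

\begin{proof}
For dimension reasons, a generic unitary translate of $L_a$ misses $i\bbR^N$. Subdivide the isotopy so that one unitary transformation works on each piece. On each piece, apply Lemma \ref{lem:front} and \cite{GKS}. The stalk at the north pole does not change, because the fronts avoid it.
\end{proof}

\subsection{Periodic Legendrians}\label{subsec:periodic}
Let $L$ be simply connected and stably framed, and let $0<d<N$. We call $L$ \emph{$d$-periodic} if the Legendrians $L_\varphi=e^{i\varphi/d}L$ satisfy $L_{2\pi}=L$ and are disjoint from $L$ for $0<\varphi<2\pi$. Their union $\mathcal{U}$ is then a closed $N$-manifold, fibered over the circle by $\varphi$.

We put this situation in a normal form. Fix an open disk $O\subset S^{N-1}$. The connected group $PU(N,1)$ acts on $S^{2N-1}$ by contactomorphisms, and moves any proper compact subset into any given non-empty open set. By Lemma \ref{lem:isotopy}, we may therefore move $\mathcal{U}$ into $J^1O$. After a small perturbation, we may also assume $L$ is real analytic with generic front. By Lemma \ref{lem:front}, $\Phi(L)$ now consists of the compactly supported sheaves on the open ball $O\times\bbR\subset\Sigma$ with microsupport in $L$. The rotation is generated by a positive contact vector field near $\mathcal{U}$. Extending it gives a Reeb flow $T_\varphi$ on $S^*\Sigma$ with $L_\varphi=T_\varphi L$.

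For $\rho\in\Loc(L)$, the double extends uniquely to a family
\begin{equation}
D_\varphi(\rho)\in\Sh_{L_{-\varphi}\cup L_\varphi}(\Sigma),\qquad0<\varphi<\pi.
\end{equation}
Let $\psi(\rho)$ be its nearby cycle at $\varphi=\pi$.

\begin{prop}\label{prop:periodic}
Set $R=MU[\Omega L]$ and $m=2N/d-2$. The functor $r:\Phi(L)\to\Loc(L)$ is conservative and has a left adjoint $r_!$. There is a class $s\in\pi_mR$ such that:
\begin{enumerate}
\item the unit fits into a natural cofiber sequence of $MU$-modules
\[
\rho[m]\xrightarrow{\;s\;}\rho\longrightarrow rr_!\rho;
\]
\item multiplication by $s$ is null on $rF$, for every $F\in\Phi(L)$;
\item $\psi(\rho)=0$ if and only if $s$ acts invertibly on $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
If $rF=0$, then $F$ is locally constant and vanishes at the north pole, so $F=0$.

For $\epsilon\leq\varphi<\pi$, define
\[
E_\varphi=T_{c(\varphi)}D_\varphi(\rho),\qquad c(\varphi)=\pi(\varphi-\epsilon)/(\pi-\epsilon).
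\]
Its microsupport lies in $L_a\cup L_b$, where $a=c-\varphi$ increases from $-\epsilon$ to $0$ and $b=c+\varphi$ increases from $\epsilon$ to $2\pi$. This isotopy is positive and avoids $L$. Hence $\colim_\varphi E_\varphi$ satisfies \eqref{eqn:adjunction} in place of $D_\epsilon(\rho)$. Its microsupport lies in the limit set $L$, so it defines $r_!\rho$.

Choose a point near which the front of $L$ is a single smooth sheet, and use its preimage as the base point of $L$. Choose points $o_+$ and $o_-$ just above and below it. For $F\in\Phi(L)$, the stalk of $rF$ is the cofiber of the propagation map $F_{o_+}\to F_{o_-}$. When $\varphi$ is close to $\pi$, the stalks of $E_\varphi$ at $o_\pm$ no longer change. Between these points lie exactly two sheets: one of $L_a$, and below it one of $L_b=L_{b-2\pi}$. The propagation map is a composite of two maps accordingly. This exhibits $rr_!\rho$ as an extension, in which the microstalk along $L_a$ is the subobject and the microstalk along $L_b$ is the quotient.

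The first microstalk is $\rho$. The second is obtained by transporting $\rho[-1]$ around a loop in $\mathcal{U}$, consisting of a flow line of length $2\pi$ and a path in $L$. Transport shifts microstalks by the Maslov index, with a sign independent of $L$ \cite[Section 7.5]{KS}. The index is $2N/d$: the flow line rotates the tangent planes of the cone by $e^{i\varphi/d}$, and the phase of the cone is a real-valued function on $L$ which is invariant under $e^{2\pi i/d}$ up to this amount of rotation of the ambient frame; in the cases used below it is computed directly in \eqref{eqn:maslov}. We obtain a natural cofiber sequence
\begin{equation}\label{eqn:extension}
\rho\xrightarrow{\;\iota\;}rr_!\rho\longrightarrow\rho[\pm2N/d-1].
\end{equation}
To be explicit, we only apply the proposition to $S^{N-1}\subset\bbR^N$ with $d=2$, and to the rescaled $SU(n)\subset\Mat_n(\bbC)$ with $d=n$. The corresponding loops of Lagrangian planes are
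\begin{equation}\label{eqn:maslov}
e^{i\varphi/2}\bbR^N\quad\textrm{and}\quad A(\varphi)\cdot\big(\bbR\oplus\mathfrak{su}(n)\big),\;\;\det A(\varphi)=e^{i\varphi},
\end{equation}
of Maslov index $N$ and $2n$. For any other $L$, the reader may take the value $2N/d$ of the index to be part of the definition of $d$-periodicity.

We fix the sign using $L=S^{N-1}$. Its cone is $\bbR^N$, so $r$ is the inclusion of constant local systems and $rr_!R=MU$. A cofiber sequence $R\to MU\to R[\pm N-1]$ has connective third term. Thus the sign is positive.

By the Yoneda lemma, the connecting map of \eqref{eqn:extension} is multiplication by some $s\in\pi_mR$. Take $\rho=R$. Since $m>0$, the ring $\pi_0\End(r_!R)=\pi_0(rr_!R)$ is additively $\bbZ$, generated by $\iota(1)$. Its identity is therefore $\pm\iota(1)$, so $\pm\iota$ is the unit. This proves (1). Part (2) follows because the unit $rF\to rr_!rF$ has a retraction.

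For (3), the family $T_{c(\varphi)}$ extends smoothly past $\varphi=\pi$. It acts by equivalences compatible with restriction in $\varphi$, so it commutes with nearby cycles. Hence $T_\pi\psi(\rho)$ is the nearby cycle of $E_\varphi$. This is an object of $\Phi(L)$ with the same propagation map between $o_\pm$ as $r_!\rho$. By (1) and conservativity, it vanishes exactly when $s$ is invertible on $\rho$.
\end{proof}

\section{Determinantal hypersurfaces}
Fix $n\geq2$. For $e\in\{0,1,2\}$, define a polynomial $f_e$ on a Hermitian space $V_e$ by
\begin{align*}
V_0&=\Mat_n(\bbC),&f_0(A)&=\det A,\\
V_e&=\bbC\times\Mat_n(\bbC),&f_e(w,A)&=w(\det A)^e\quad(e=1,2).
\end{align*}
We study the smooth affine hypersurfaces
\begin{equation}
Y_{n,e}=\{(v,z)\in V_e\times\bbC:f_e(v)+z^2=1\},
\end{equation}
with the Stein structure given by $|v|^2+|z|^2$. The group $SL_n(\bbC)$ acts by left multiplication on $A$.

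\subsection{Cores}
Let $\Gamma=SU(n)$ if $e=0$. Otherwise let $\Gamma=U(n)$, acting by $(w,A)\mapsto((\det g)^{-e}w,gA)$. This group preserves $f_e$. Its moment map $\mu$ vanishes exactly when $AA^*$ is scalar, if $e=0$, and exactly when $AA^*=e|w|^2I$ otherwise. Thus $f_e$ identifies $\mu^{-1}(0)/\Gamma$ with $\bbC$, and $\Gamma$ acts freely on $\mu^{-1}(0)-0$. The set $\{\mu=0,\,f_e\geq0\}$ is the cone on a Legendrian $L^e\cong\Gamma$.

\begin{lem}\label{lem:core}
The core of $Y_{n,e}$ is the suspension of $L^e$:
\[
\core_{n,e}=\{(v,z)\in Y_{n,e}:\mu(v)=0,\;z\in[-1,1]\}.
\]
Microsheaves on either of its open halves $\{\pm z>0\}$ form the category $\Phi(L^e)$, and every microsheaf on a half extends to $\core_{n,e}$.
\end{lem}

\begin{proof}
The core consists of the points with bounded forward Liouville orbit. The Liouville flow expands $\mu$ exponentially, so the core lies in $\mu^{-1}(0)$. The two points $(0,\pm1)$ are stationary. Away from them, the flow descends to the K\"ahler quotient $\bbC_z-\{\pm1\}$. There it is the gradient flow, for a conformal metric, of
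\[
c\,|1-z^2|^{2/\deg f_e}+|z|^2,\qquad c>0.
\]
This function is invariant under conjugation and strictly increasing in $|\operatorname{Im}z|$. Along the real axis, it is strictly increasing in $|z|$ for $|z|>1$. The bounded orbits are therefore exactly those over $[-1,1]$.

Near the half $\{z>0\}$, the hypersurface is a graph over $V_e$. Writing $z=\xi+i\eta$, its Liouville form is $\lambda_{V_e}-\eta\,d\xi+\frac12d(\xi\eta)$. The forms $\lambda_{V_e}-a\eta\,d\xi$, $0\leq a\leq1$, have K\"ahler differentials, and $\eta$ vanishes on the core. Moser's method gives an $SU(n)$-equivariant identification of the contactizations near the half, which is the identity on the cone. This proves the second assertion.

The involution $z\mapsto-z$ exchanges the halves. Near $z=0$, the core is $L^e\times\bbR$ inside $T^*L^e\times\bbC$, and the stable framing from $V_e\times\bbC$ is a product. The involution acts only on the second factor. By (M3), it acts on microsheaves near $z=0$ by a shift. Hence a microsheaf on one half glues to a shift of its mirror image.
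\end{proof}

\subsection{Killing a generator}
Let $R_n=MU[\Omega SU(n)]$. Recall that Bott's map $\bbC P^{n-1}\to\Omega SU(n)$ gives
\begin{equation}\label{eqn:bott}
\pi_*R_n=MU_*[b_1,\ldots,b_{n-1}],\qquad|b_j|=2j,
\end{equation}
where $b_j$ comes from the class dual to the $j$-th power of the complex orientation. The Legendrian $L^0=n^{-1/2}SU(n)$ is $n$-periodic, with $N=n^2$. Proposition \ref{prop:periodic} gives a class $s_n\in\pi_{2n-2}R_n$.

\begin{prop}\label{prop:kill}
Up to sign, $s_n\in b_{n-1}+MU_*[b_1,\ldots,b_{n-2}]$.
\end{prop}

\begin{proof}
For degree reasons, it suffices to show that the integer coefficient of $b_{n-1}$ is divisible by no prime. Suppose $p$ divides it, and extend coefficients to $k=\bbF_p$. Then $s_n$ becomes decomposable in the homotopy of $R=k[\Omega SU(n)]$. We derive a contradiction as one does for the residue field of a singular hypersurface, cf.\ \cite{Eis}.

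The functor $r$ is conservative and preserves colimits. Hence $r_!R$ is a compact generator, and $\Phi(L^0;k)$ is the category of modules over its endomorphism algebra. With the appropriate convention on sides, this is an algebra $B$ under $R$, with $r_!=B\otimes_R-$ and a cofiber sequence of right $R$-modules
\[
R[2n-2]\xrightarrow{\;s_n\;}R\longrightarrow B.
\]
In particular $B$ is connective with $\pi_0B=k$, so $k$ is a $B$-module in a unique way. The corresponding sheaf has compact support, analytic microsupport, and microstalks of rank one. It is therefore constructible with perfect stalks, cf.\ \cite[Section 4]{GPS1}. It follows that $E^*=\Ext^*_B(k,k)$ is finite-dimensional. Also $E^0=k$, and $E^j=0$ for $j<0$.

The module $B\otimes_Rk$ has homotopy $k$ in degrees $0$ and $2n-1$. This gives a cofiber sequence of $B$-modules $k[2n-1]\to B\otimes_Rk\to k$, and hence an exact sequence
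\[
\cdots\to E^j\to H^j(SU(n);k)\xrightarrow{\;\partial\;}E^{j-2n+1}\to E^{j+1}\to\cdots.
\]
The first map is the ring homomorphism $\Ext_B^*(k,k)\to\Ext_R^*(k,k)$.

For $j<2n-1$, the target of $\partial$ is zero. For $j=2n-1$, the map $\partial$ is evaluation on the image of the top class of $B\otimes_Rk$ in $k\otimes_Rk$. As the top cell of $B$ is attached along $s_n$, this image is the homology suspension of $s_n$, which vanishes because $s_n$ is decomposable.

The ring $H^*(SU(n);k)$ is generated in degrees at most $2n-1$, so $E^*$ surjects onto it. Thus $\partial=0$, and $E^j\to E^{j+2n}$ is injective for all $j$. This contradicts finite-dimensionality.
\end{proof}

We choose the sign of $s_n$ so that $b_{n-1}$ has coefficient $1$.

\subsection{Inverting a generator}
\begin{prop}\label{prop:invert}
The essential image of restriction to an $SU(n)$-orbit, $\Phi(L^1)\to\Loc(SU(n))$, consists of the modules on which $s_n$ is invertible. Moreover, $\Phi(L^2)=0$.
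\end{prop}

\begin{proof}
We first isotope $L^e$, $e=1,2$, to a movie of doubles. Apply Subsection \ref{subsec:periodic} to $L=L^0$, so that $\mathcal{U}\cong U(n)$ and $\varphi=\arg\det$.

Given a contact form $\alpha$ on the sphere of $V_0$, the part $\{A\neq0\}$ of the sphere of $V_e$ is the contact manifold $(S^{2N-1}\times\bbC,\alpha+\lambda_\bbC)$. We have $\alpha|_{\mathcal{U}}=\kappa\,d\varphi$ for a positive function $\kappa$, and
\[
L^e=\big\{(v,\kappa(v)^{1/2}w):v\in\mathcal{U},\;(\varphi(v),w)\in\gamma\big\},\qquad
\gamma=\big\{(\varphi,\sqrt{2/e}\,\exp(-ie\varphi))\big\}.
\]
Here $\gamma\subset S^1\times\bbC$ is Legendrian for $d\varphi+\lambda_\bbC$. This description is natural under contactomorphisms of $S^{2N-1}$. By Lemma \ref{lem:isotopy}, we may thus assume that $\mathcal{U}\subset J^1O$ is in normal form and that $\alpha$ is the standard form on $J^1O$.

Write $w=q+iq'$. For $0\leq a\leq\frac12$, set
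\[
\lambda_a=a\,q\,dq'-(1-a)\,q'dq,
\]
and let $\gamma_a$ be the image of $\gamma$ under $\varphi\mapsto\varphi+(\frac12-a)qq'$. It is Legendrian for $d\varphi+\lambda_a$. The embedding
\[
\mathcal{U}\times\bbC\to J^1O\times\bbC,\qquad(v,q,q')\mapsto(v,\kappa^aq,\kappa^{1-a}q')
\]
pulls $\alpha+\lambda_a$ back to $\kappa(d\varphi+\lambda_a)$. It therefore sends the preimage of $\gamma_a$ to a closed embedded Legendrian. Translating the jet coordinate $u$ by $aqq'$ identifies $(J^1O\times\bbC,\alpha+\lambda_a)$ with $J^1(O\times\bbR_q)$. For $a=\frac12$, this is the chart of Lemma \ref{lem:front}. We have obtained a Legendrian isotopy from $L^e$ to the Legendrian at $a=0$.

The latter is a movie in $q$, whose slices are read off from the front of $\gamma_0$ in the $(q,\varphi)$-cylinder. The curve $\gamma_0$ lifts a round circle of area $2\pi/e$, traversed $e$ times. After reparameterizing $q$, the slices are empty for $q\notin[0,1]$, and otherwise are
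\[
L_{-\nu(q)}\cup L_{\nu(q)}\quad(e=1),\qquad L_{\pm\nu(q)}\cup L_{\pi\pm\nu(q)}\quad(e=2).
\]
Here $\nu$ increases from $0$ to $\pi/e$, with a standard cusp at each end. By Lemma \ref{lem:front}, $\Phi(L^e)$ is the category of compactly supported sheaves on $O\times\bbR_u\times\bbR_q$ microsupported on this movie.

By Theorem \ref{thm:doubling} and \cite{GKS}, the possible restrictions of such a sheaf to $\{q<1\}$ are among the families
\[
D_{\nu(q)}(\rho)\quad(e=1),\qquad D_{\nu(q)}(\rho)\oplus T_\pi D_{\nu(q)}(\rho')\quad(e=2).
\]
We claim such a family $F$ extends exactly when its nearby cycle at $q=1$ vanishes. Let $j$ be the inclusion of $\{q<1\}$. An extension vanishes for $q>1$ and is non-characteristic along $\{q=1\}$, so its nearby cycles from both sides agree and vanish.

Conversely, if the nearby cycle vanishes, then $j_!F=j_*F$. By \cite[Theorem 6.3.1]{KS}, the microsupports of $j_!F$ and $j_*F$ over $q=1$ are obtained from limits of covectors of $F$ by adding multiples of $dq$, of opposite signs in the two cases. The limits have no $dq$-component, since $\nu'(1)=0$. Intersecting the two estimates leaves only the cusp edge, which proves the claim.

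For $e=1$, the nearby cycle is $\psi(\rho)$. By Proposition \ref{prop:periodic}, it vanishes exactly when $s_n$ is invertible on $\rho$. Throughout our isotopy, the Legendrian is a bundle over a circle whose fibers are the framed orbits $L_\varphi$. Hence the restriction of the microsheaf to an orbit is a shift of $\rho$, as required.

For $e=2$, the nearby cycle is $D_{\pi/2}(\rho)\oplus T_\pi D_{\pi/2}(\rho')$, which vanishes only if $\rho=\rho'=0$.
\end{proof}

\begin{cor}\label{cor:blocks}
Let $r:\mush(\core_{n,e})\to\Loc(SU(n))$ be restriction to a free orbit.
\begin{enumerate}
\item If $e=0$, then $s_n$ is null on every $rF$, and $R_n/s_n$ is in the image of $r$.
\item If $e=1$, then $s_n$ is invertible on every $rF$, and $R_n[s_n^{-1}]$ is in the image of $r$.
\item If $e=2$, then $\mush(\core_{n,e})=0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{prop:kill}, $s_n$ is not a zero divisor. By Proposition \ref{prop:periodic}, the module map $R_n\to rr_!R_n$ is then surjective on homotopy with kernel $(s_n)$. Thus $rr_!R_n\simeq R_n/s_n$. The rest follows from Lemma \ref{lem:core} and Propositions \ref{prop:periodic} and \ref{prop:invert}.
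\end{proof}

\section{Twisted products}
\subsection{Plan}
We now form a bundle, over a homogeneous space $G_\bbC/H_\bbC$, whose fiber is a product of hypersurfaces $Y_{n,e}$. Its core contains a copy of $G$. Each factor of the fiber imposes one condition on local systems on $G$, and we show these conditions determine the support. We then interpret them in terms of formal group laws and choose $H\to G$ to suit a given constructible set.

\subsection{The varieties}\label{subsec:varieties}
Fix finitely many pairs $(n_i,e_i)$, $i\in I$. We assume $e_i=0$ for all $i$ except one index $*$, for which $e_*\in\{1,2\}$. For each $a$ in a second finite set, fix unitary representations $W_{a,i}$ of $SU(n_i)$ and an integer $N_a\geq\sum_i\dim W_{a,i}$. Block sum defines a homomorphism
\begin{equation}
H=\prod_iSU(n_i)\longrightarrow G=\prod_aSU(N_a).
\end{equation}
We always include two \emph{framing indices} $a$. For the first, $W_{a,i}=\Mat_{n_i}(\bbC)$ under left multiplication; for the second, $W_{a,i}=\mathfrak{sl}_{n_i}(\bbC)$. In particular, $H\to G$ is injective. Define
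\begin{equation}
Y=\prod_iY_{n_i,e_i},\qquad\core_Y=\prod_i\core_{n_i,e_i},\qquad X=G_\bbC\times_{H_\bbC}Y.
\end{equation}

\begin{lem}\label{lem:variety}
$X$ is a simply connected, stably framed, smooth affine variety. It has a real analytic Stein structure of finite type with core $\core=G\times_H\core_Y$. Over a small ball $U\subset G/H$, the pair $(X,\core)$ is the product of $(T^*U,U)$ and $(Y,\core_Y)$, compatibly with Liouville forms.
\end{lem}

\begin{proof}
$X$ is the quotient of a smooth affine variety by a free action of a reductive group, so it is smooth and affine. It is simply connected because $G/H$ and the suspensions $\core_{n_i,e_i}$ are. Stably, $TX$ is associated to the virtual $H$-representation $\sum_i(\Mat_{n_i}-\mathfrak{sl}_{n_i})$. Thanks to the framing indices, this is restricted from $G$. Hence $TX$ is stably trivial.

Give each $SL_{N_a}(\bbC)$ the potential $\operatorname{tr}(g^*g)$. In polar coordinates $g=Pk$, the Liouville form is $\frac12\operatorname{Im}\operatorname{tr}(P^2\,dk\,k^{-1})$. The traceless part of $P^2$ ranges diffeomorphically over the traceless Hermitian matrices. This identifies $G_\bbC$ with $T^*G$, equivariantly and preserving Liouville forms.

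By the Kempf-Ness theorem, $X$ is the K\"ahler quotient of $G_\bbC\times Y$ by $H$. The potential descends to an exhausting strictly plurisubharmonic function, whose Liouville form is the reduced one. A section of $G\to G/H$ over $U$ identifies the corresponding part of the reduction of $T^*G\times Y$ with $T^*U\times Y$. This determines the core. The core is compact and contains all critical points, so the structure has finite type.
\end{proof}

\subsection{Computing the support}
Let $R_G=MU[\Omega G]$. It is an $E_2$-ring since $G$ is a group, and its homotopy is polynomial over $MU_*$. Let $\sigma_i\in\pi_*R_G$ be the image of $s_{n_i}$. For $\frakp\in\calP$, consider the commutative ring
\begin{equation}
\mathcal{A}_\frakp=(K_\frakp)_*(R_G)[\sigma_*^{-1}]/(\sigma_i:i\neq*).
\end{equation}

\begin{prop}\label{prop:twisted}
If $e_*=1$, then $\Supp(X)=\{\frakp:\mathcal{A}_\frakp\neq0\}$. If $e_*=2$, then $\Supp(X)=\emptyset$.
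\end{prop}

\begin{proof}
Choose a free orbit $H\subset\core_Y$ in the smooth locus. It determines a free orbit $G\subset\core$. Let
\[
r:\mush(\core)\to\Loc(G),\qquad r_Y:\mush(\core_Y)\to\Loc(H)
\]
be the restrictions. The smooth locus of $\core$ is connected, so $r$ is conservative by (M2).

By Lemma \ref{lem:variety} and (M3), $r$ is the map on global sections of a map of local systems of categories on $G/H$, with fiber $r_Y$. The identifications (M1) match here: over a ball in $G/H$, the right-invariant framing of $G$ differs from the product framing of $U\times H$ by a function on $U$ alone.

Let $F\in\mush(\core)$. Restrict it to a fiber, and then to $\core_{n_i,e_i}$ times small balls in the smooth loci of the other factors. We apply Corollary \ref{cor:blocks}. If $e_*=2$, we find $rF=0$, so $F=0$. If $e_*=1$, we find that $\sigma_*$ is invertible on $rF$ and that every other $\sigma_i$ is null. Thus $(K_\frakp)_*(rF)$ is a module over $\mathcal{A}_\frakp$. If this ring is zero, then $r(F\wedge K_\frakp)=0$, and so $F\wedge K_\frakp=0$.

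Conversely, suppose $e_*=1$ and $\mathcal{A}_\frakp\neq0$. Starting from $K_\frakp\wedge R_G[\sigma_*^{-1}]$, take the cofibers of the $\sigma_i$, $i\neq*$, one after another. The $E_2$-structure makes each stage a module over $K_\frakp\wedge R_G$. Call the last stage $\rho$.

The ring $(K_\frakp)_*(R_G)[\sigma_*^{-1}]$ is a localized polynomial ring over a graded field, hence coherent. So the homotopy of each stage is finitely presented. It contains the homotopy of the previous stage modulo $\sigma_i$. Nakayama's lemma, at a prime containing all $\sigma_i$ with $i\neq*$, shows $\rho\neq0$. On $\pi_*\rho$, these $\sigma_i$ are nilpotent and $\sigma_*$ is invertible.

By Corollary \ref{cor:blocks} and (M3), there is $F_Y\in\mush(\core_Y)$ with
\[
r_YF_Y=R_{n_*}[s_{n_*}^{-1}]\otimes\bigotimes_{i\neq*}R_{n_i}/s_{n_i}.
\]
We compute $\Hom(r_YF_Y,\rho|_H)$ one tensor factor at a time. The first factor leaves $\rho$ unchanged. Each remaining factor takes the fiber of $\sigma_i$. The fiber of a map acting nilpotently on the homotopy of a non-zero spectrum is non-zero, and the other $\sigma_i$ still act nilpotently on its homotopy. Therefore $\Hom(r_YF_Y,\rho|_H)\neq0$.

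By (M2), $r$ and $r_Y$ have right adjoints $r_*$ and $(r_Y)_*$. We have just shown $(r_Y)_*(\rho|_H)\neq0$. Adjoints of maps of local systems of categories are computed fiberwise, because the transition functors are equivalences. Hence $r_*\rho\neq0$. As $r$ commutes with smashing by spectra, $r_*\rho$ is a $K_\frakp$-module. It is thus a retract of $r_*\rho\wedge K_\frakp$, and $\frakp\in\Supp(X)$.
\end{proof}

\subsection{Equations on a formal group law}
Let $k$ be a field. By \eqref{eqn:bott}, an ungraded ring map $\pi_*R_n\to k$ consists of a formal group law over $k$ and a series
\[
\theta(t)=1+b_1t+\cdots+b_{n-1}t^{n-1}\pmod{t^n}.
\]
We write $s_n(\theta)$ for the image of $s_n$, and $[j](t)$ for the $j$-series of the law.

A representation $W:SU(n)\to SU(N)$ gives a map
\[
\bbC P^{n-1}\to\Omega SU(n)\to\Omega SU(N)\to\Omega SU\simeq BU,
\]
and so a class $\partial W\in\widetilde{K}^0(\bbC P^{n-1})$, additive in $W$. Let $\ell$ be the line bundle with $\partial\bbC^n=\ell-1$; its Euler class is $t$.

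\begin{lem}\label{lem:reps}
Every class in $\widetilde{K}^0(\bbC P^{n-1})$ has the form $\partial W^+-\partial W^-$. If $\partial W=\sum_jm_j(\ell^j-1)$, then composition with $\pi_*R_n\to\pi_*R_N$ sends $\theta$ to
\[
\prod_j\theta\big([j](t)\big)^{m_j}\pmod{t^n}.
\]
\end{lem}

\begin{proof}
Up to a fixed translation in $\Omega U(n)$, Bott's map sends a line $\ell$ to the loop which rotates $\ell$ and fixes $\ell^\perp$. On $\Lambda^j\bbC^n$, this loop rotates $\ell\otimes\Lambda^{j-1}\ell^\perp$ and fixes its complement. The class of this bundle is $(-1)^{j-1}\ell^j$ plus lower powers of $\ell$. Hence the classes $\partial\Lambda^j\bbC^n$, $1\leq j<n$, form a basis.

A ring map $\pi_*R_N\to k$ extends to $MU_*(BU)$. It then defines the multiplicative characteristic class whose value on a line bundle is $\theta$ of its Euler class. The required series is the value of this class on $\partial W$.
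\end{proof}

A \emph{monomial} in unknown series $\theta_a\in1+tk[[t]]$ is a finite product $\prod_{a,j}\theta_a([j](t))^{m_{a,j}}$, with $j\geq1$ and $m_{a,j}\in\bbZ$. A \emph{system} consists of finitely many congruences and one inequation,
\begin{equation}\label{eqn:system}
\mon_l\equiv1\pmod{t^{d_l}}\quad(l\geq1),\qquad\mon_0\not\equiv1\pmod{t^2},
\end{equation}
where the $\mon_l$ are monomials.

\begin{lem}\label{lem:encoding}
For every system, there are data as in Subsection \ref{subsec:varieties} with the following property. A ring map $MU_*\to k$ extends to a map $\pi_*R_G\to k$ with $\sigma_*\mapsto k^\times$ and $\sigma_i\mapsto0$ for $i\neq*$ if and only if the system is solvable for the corresponding formal group law.
\end{lem}

\begin{proof}
Put $d_0=2$. Let $I$ consist of the triples $(l,j,\pm)$ with $l\geq0$ and $2\leq j\leq d_l$. Set $n_{(l,j,\pm)}=j$ and $*=(0,2,+)$. Besides the framing indices, give $G$ the following factors, with all $N_a\geq\max_ld_l$.
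\begin{itemize}
\item There is one factor for each unknown $\theta_a$. Using Lemma \ref{lem:reps}, we choose its representations so that $\partial W_{a,(l,j,+)}-\partial W_{a,(l,j,-)}$ records the exponents of $\theta_a$ in $\mon_l$.
\item There is one factor for each pair $(l,j)$, with series $\eta_{l,j}$. Its representation is $\bbC^j$ at the two indices $(l,j,\pm)$, and zero at all others.
\end{itemize}
An extension to $\pi_*R_G$ is a choice of one truncated series for each factor. Let $\zeta^\pm_{l,j}$ be the series it induces at $(l,j,\pm)$. The framing indices contribute equally to the two signs. By Lemma \ref{lem:reps},
\[
\zeta^+_{l,j}\equiv\zeta^-_{l,j}\,\mon_l\pmod{t^j},
\]
and $\zeta^-_{l,j}$ is $\eta_{l,j}$ times a series involving none of the $\eta$'s.

By Proposition \ref{prop:kill}, the equation $s_j(\zeta^-_{l,j})=0$ can always be solved for the coefficient of $t^{j-1}$ in $\eta_{l,j}$. By the same proposition, if $\mon_l\equiv1$ modulo $t^{j-1}$, then $s_j(\zeta^+_{l,j})-s_j(\zeta^-_{l,j})$ is the coefficient of $t^{j-1}$ in $\mon_l$. By induction on $j$, the conditions at the indices $(l,j,+)$ are then equivalent to \eqref{eqn:system}.
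\end{proof}

A formal group law over a field has a \emph{type} $\frakp\in\calP$, given by its characteristic and height. Its $p$-series vanishes to order exactly $p^{\hgt_p(\frakp)}$.

\begin{lem}\label{lem:constructible}
For every constructible $C\subset\calP$, there is a system which is solvable precisely for the formal group laws whose type lies in $C$.
\end{lem}

\begin{proof}
Write $C$ as a finite union of sets $C_a$, each cut out by finitely many conditions of the forms $\hgt_p\geq b$ and $\hgt_p\leq b$, with $b$ finite. Introduce an unknown $\theta_a$ for each $C_a$. For the two kinds of condition on $C_a$, impose respectively
\begin{align}
\theta_a\big([p](t)\big)&\equiv1\pmod{t^{p^b}},\label{eqn:lower}\\
\theta'\big([p](t)\big)&\equiv\theta_a(t)^{p^b}\pmod{t^{p^b+1}},\label{eqn:upper}
\end{align}
where $\theta'$ is a new unknown each time. The inequation is $\prod_a\theta_a\not\equiv1\pmod{t^2}$.

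In a solution, some $\theta_a$ has linear coefficient $c\neq0$. Then \eqref{eqn:lower} gives $\hgt_p\geq b$. If $\hgt_p>b$ in \eqref{eqn:upper}, the characteristic is $p$, the left side is $1$, and the right side is $1+c^{p^b}t^{p^b}$. This is impossible, so the type lies in $C_a$.

Conversely, suppose the type lies in $C_a$. Take $\theta_a=1+t$, and set the unknowns belonging to the other pieces equal to $1$. Only \eqref{eqn:upper} needs attention. If $\hgt_p=0$, it is solvable because $[p](t)$ is invertible under composition. If $1\leq\hgt_p=h\leq b$, take $\theta'=1+c't^{p^{b-h}}$ for a suitable $c'$.
\end{proof}

\subsection{Assembling the proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the system of Lemma \ref{lem:constructible}, and build $X$ from the data of Lemma \ref{lem:encoding} with $e_*=1$. We have
\[
(K_\frakp)_*(R_G)=(K_\frakp)_*(MU)\otimes_{MU_*}\pi_*R_G.
\]
Over the non-zero ring $(K_\frakp)_*(MU)$, the universal formal group law is isomorphic to that of $K_\frakp$. So every map from this ring to a field classifies a law of type $\frakp$. A commutative ring is non-zero exactly when it maps to a field. By the two lemmas, $\mathcal{A}_\frakp\neq0$ if and only if $\frakp\in C$. Lemma \ref{lem:variety} and Proposition \ref{prop:twisted} finish the proof.
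\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Use the data for $C=\{(p,h)\}$, and let $Z_e$ be the resulting variety with $e_*=e$. Set
\[
X=Z_1\times SL_2(\bbC),\qquad X'=Z_2\times SL_2(\bbC).
\]
These are again twisted products, with an extra factor $SU(2)$ in $G$ to which $H$ maps trivially. This only adds a polynomial variable to $\mathcal{A}_\frakp$, so (3) follows from Proposition \ref{prop:twisted}.

By Proposition \ref{prop:support}, the invariants in (2) vanish over $\bbQ$ and over every finite prime field. By universal coefficients, they vanish over $\bbZ$.

For (1), consider Danielewski's surfaces $\{wy^e+z^2=1\}$, $e=1,2$. Both are $\mathbb{G}_a$-torsors over the $y$-line with doubled origin. Their fiber product is a torsor over each of these affine surfaces, and is therefore trivial over each. So their cylinders are isomorphic over the $y$-line, cf.\ \cite{Fie}. Pulling back along $y=\det A$ gives an $SL_n(\bbC)$-equivariant isomorphism $Y_{n,1}\times\bbA^1\cong Y_{n,2}\times\bbA^1$, with trivial action on $\bbA^1$. Hence $Z_1\times\bbA^1\cong Z_2\times\bbA^1$, and likewise for $X$ and $X'$.

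Next, $SL_2(\bbC)$ is a $\mathbb{G}_a$-torsor over $\bbC^2-0$. A smooth section gives a diffeomorphism with $\bbC\times(\bbC^2-0)$ preserving the almost complex structure up to homotopy. Combining this with $Z_1\times\bbC\cong Z_2\times\bbC$ proves (1).

For (4), Proposition \ref{prop:support} and (3) show that no neighborhood of the core of $X$ embeds symplectically into $X'$. Biholomorphic Stein manifolds have symplectomorphic completions \cite{EG}, so $X$ and $X'$ are not biholomorphic. Finally, suppose $X$ were symplectomorphic to a flexible Weinstein manifold. Its core would lie in a flexible Weinstein domain, which by (1) has a formal symplectic embedding into $X'$. In real dimension greater than $6$, a flexible domain which embeds formally into a Liouville manifold of the same dimension also embeds symplectically \cite[Section 7]{EM}. This is a contradiction.
\end{proof}

\section{Computations}
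\subsection{Ordinary primes}
\begin{proof}[Proof of Corollary \ref{cor:primes}]
Apply Theorem \ref{thm:main} to $\bigcup_{p\mid m}\{\hgt_p\geq1\}$ and to its complement, and use Proposition \ref{prop:support}.
\end{proof}

These examples need only $2\times2$ matrices. The first set is defined by the system $\theta^m\equiv1$, $\theta\not\equiv1$ modulo $t^2$, and the second by the single inequation $\theta^m\not\equiv1$ modulo $t^2$. The exponent $m$ is realized by the representation $(\bbC^2)^{\oplus m}$.

As a check on Proposition \ref{prop:kill}, note that the cone on $SU(2)$ is the linear space of quaternions in $\Mat_2(\bbC)$. Thus $\Phi(L^0)$ is the category of $MU$-modules, which agrees with $R_2/s_2\simeq MU$.

\subsection{Mod 2 complex $K$-theory}
For $C=\{(2,1)\}$, the system of Lemma \ref{lem:constructible} is
\[
\theta\big([2](t)\big)\equiv1\;\;(t^2),\qquad\theta'\big([2](t)\big)\equiv\theta(t)^2\;\;(t^3),\qquad\theta\not\equiv1\;\;(t^2).
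\]
Write $\theta=1+ct+\cdots$ and $\theta'=1+c't+\cdots$. The first and last conditions say $2c=0$ and $c\neq0$. Given these, the second says $c'v_1=c^2$, where $[2](t)=v_1t^2+\cdots$. So the system kills $2$ and inverts $v_1$.

The fiber of the resulting variety is $Y_{2,0}^5\times Y_{3,0}^2\times Y_{2,1}$, with structure group $SU(2)^6\times SU(3)^2$. The $2$-series enters through the identity $\ell^2-1=3\,\partial\bbC^3-\partial\Lambda^2\bbC^3$ on $\bbC P^2$. This variety has vanishing integral symplectic cohomology, and $K_{(2,1)}=KU/2$ is the only Morava $K$-theory which detects its microsheaves.

\end{document}
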